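\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\thin}{\mathrm{thin}}
\newcommand{\girth}{\mathrm{girth}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fl}{\mathfrak{l}}

\begin{document}

\title{Near-Ramanujan graphs of every degree\\ beyond the Erd\H{o}s--Sachs bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show how to turn a Ramanujan graph of logarithmic girth into a near-Ramanujan graph of any smaller degree $d\ge3$. The girth does not decrease, and the number of vertices grows by a constant factor.

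As a result, for every $d\ge3$ and $\epsilon>0$ we construct, in deterministic polynomial time, $d$-regular $N$-vertex graphs whose nontrivial eigenvalues have magnitude at most $2\sqrt{d-1}+\epsilon$ and whose girth is at least $(\frac43-\epsilon)\log_qN$. Here $q$ is the least prime power with $q\ge d-1$. For small $\epsilon$ this girth exceeds $1.22\log_{d-1}N$ in every degree, and so passes the bound $\log_{d-1}N$ at which the known greedy and random constructions stop. When $d-1$ is a prime power we get non-bipartite graphs that are exactly Ramanujan and have girth $(\frac43-o(1))\log_{d-1}N$. Our method also shows that for every $0<c<1$, almost all $d$-regular $n$-vertex graphs of girth at least $c\log_{d-1}n$ are near-Ramanujan.
\end{abstract}

\section{Introduction}

A finite $d$-regular graph can resemble the infinite $d$-regular tree in two ways. It can have large \emph{girth}, meaning that its shortest cycle is long, and it can have nearly the same spectrum. This paper is about achieving both at once for an arbitrary degree $d\ge3$.

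The Moore bound says that the girth of a $d$-regular $n$-vertex graph is at most $(2+o(1))\log_{d-1}n$. Erd\H{o}s and Sachs \cite{ES63} attained $(1-o(1))\log_{d-1}n$ by a combinatorial argument, and the random greedy process of Linial and Simkin \cite{LS19} attains $c\log_{d-1}n$ for every $c<1$. No greedy or random method is known to give a constant larger than $1$. Algebraic constructions do: the constant $4/3$ was reached when $d-1$ is a prime power \cite{LPS88,Mar88,Mor94}, and Dahan \cite{Dah14} approached it for all large $d$. Kadria and Roditty \cite[Section~2.1]{KR26} quote a recent construction with constant $8/5$. We know of no Ramanujan bound for it, and we do not use it.

\begin{definition}
Let $G$ be a $d$-regular graph whose adjacency matrix $A_G$ has eigenvalues $d=\lambda_1\ge\dots\ge\lambda_n$. Put $\lambda(G)=\max\{\lambda_2,|\lambda_n|\}$. We call $G$ \emph{Ramanujan} if $\lambda(G)\le2\sqrt{d-1}$, and \emph{$\epsilon$-near-Ramanujan} if $\lambda(G)\le2\sqrt{d-1}+\epsilon$. In the \emph{bipartite} versions of these notions, $\lambda_n=-d$ is also disregarded.
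\end{definition}

The value $2\sqrt{d-1}$ is asymptotically optimal by the Alon--Boppana bound \cite{Nil91}. Without a girth requirement, it is now known to be attainable in every degree. Random regular graphs are near-Ramanujan with high probability \cite{Fri08,Bor20} and Ramanujan with probability bounded away from zero \cite{HMY24}. Bipartite Ramanujan graphs were obtained in \cite{MSS15}, explicit near-Ramanujan graphs in \cite{MOP20,Alo21}, and explicit Ramanujan graphs in the recent preprint \cite{OAI26}. None of these statements provides logarithmic girth.

When $d-1$ is a prime power, the graphs of \cite{LPS88,Mar88,Mor94} have both properties. Their girth bounds are $(\frac43-o(1))\log_{d-1}n$ in the bipartite case and $(\frac23-o(1))\log_{d-1}n$ in the non-bipartite case. For general $d$, the closest earlier work, and our starting point, is that of Paredes.

\begin{theorem}[\cite{Par20}]\label{thm:par}
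Fix $d\ge3$, $\epsilon>0$ and $c<1/4$. There are polynomial-time constructions of $\epsilon$-near-Ramanujan $d$-regular graphs on $n(1+o(1))$ vertices: a randomized one with girth at least $c\log_{d-1}n$, and a deterministic one with girth $\Omega(\sqrt{\log n})$.
\end{theorem}

Paredes asked whether a deterministic construction can reach logarithmic girth, and whether a randomized one can reach $c=0.99$.

\subsection{Our results}

Our main result answers both questions, with a constant larger than $1$.

\begin{theorem}\label{thm:main}
Fix $d\ge3$ and $\epsilon>0$, and let $q$ be the least prime power with $q\ge d-1$. There is a deterministic $\mathrm{poly}(n)$-time algorithm that, for every sufficiently large $n$, outputs a $d$-regular $N$-vertex graph $G$ such that:
\begin{itemize}
\item $n\le N\le(1+\epsilon)n$;
\item $\lambda(G)\le2\sqrt{d-1}+\epsilon$;
\item $\girth(G)\ge(\frac43-\epsilon)\log_qN$.
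\end{itemize}
\end{theorem}

In units of $\log_{d-1}N$, the limiting constant is $\frac43\log(d-1)/\log q$. It tends to $4/3$ as $d\to\infty$, and its least value is $1.227\ldots$, at $d=7$. As far as we know, even the existence of such graphs with a constant above $1$ was open when $d-1$ is not a prime power.

Theorem~\ref{thm:par} starts from a graph with the right spectrum and repairs its girth. We start from a graph with the right girth and the wrong degree, and change the degree.

\begin{theorem}\label{thm:thin}
Fix integers $q+1\ge d\ge3$ and $s\ge1$, and reals $a,\epsilon>0$. There is a deterministic polynomial-time algorithm $\thin$ with the following guarantee. Let $X$ be a $(q+1)$-regular graph with a sufficiently large number $|X|$ of vertices, such that
\[
\girth(X)\ge a\log|X|,\qquad \lambda(X)\le\sqrt{d-1}+\frac q{\sqrt{d-1}}.
\]
Then:
\begin{itemize}
\item $\thin(X)$ is $d$-regular and has $s\binom{q+1}d|X|$ vertices;
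\item $\lambda(\thin(X))\le2\sqrt{d-1}+\epsilon$;
\item $\girth(\thin(X))\ge\girth(X)$.
\end{itemize}
\end{theorem}

Every Ramanujan graph $X$ satisfies the spectral hypothesis, by the AM--GM inequality. Benjamini, Fraczyk and Kun \cite{BFK20} found expanding subgraphs of large girth inside good expanders, but without the optimal eigenvalue bound. We prove Theorem~\ref{thm:thin} in Section~\ref{sec:thin}.

A bipartite $X$ would give a bipartite output, and the classical girth bound for non-bipartite $X$ is too weak for Theorem~\ref{thm:main}. We double that bound by working at prime power levels and applying Roth's theorem to the odd cycles.

\begin{theorem}\label{thm:base}
For every prime power $q$ there is a sequence $(X_i)$ of $(q+1)$-regular graphs with
\[
\lambda(X_i)\le2\sqrt q,\qquad \girth(X_i)\ge\bigl(\tfrac43-o(1)\bigr)\log_q|X_i|.
\]
The ratio $|X_{i+1}|/|X_i|$ is a constant larger than $1$, and $X_i$ can be built in time $\mathrm{poly}(|X_i|)$.
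\end{theorem}

Theorems~\ref{thm:base} and~\ref{thm:main} are proved in Section~\ref{sec:explicit}.

Below the Erd\H{o}s--Sachs bound, our method shows that optimal expansion is typical. The next statement, proved in Section~\ref{sec:uniform}, is Friedman's theorem conditioned on large girth. It does not follow from the unconditioned theorem, because the conditioning event has superpolynomially small probability \cite{MWW04}.

\begin{theorem}\label{thm:uniform}
Fix $d\ge3$, $\epsilon>0$ and $0<c<1$. For large even $n$, let $G$ be uniform among the $d$-regular graphs on $[n]$ of girth at least $c\log_{d-1}n$. Then $\lambda(G)\le2\sqrt{d-1}+\epsilon$ with probability $1-O(1/n)$.
\end{theorem}

The proofs of Theorems~\ref{thm:thin} and~\ref{thm:uniform} share one idea. We fix the edges a few at a time, and replace the undecided edges by their average. A short non-backtracking walk meets each decision at most once, because the girth is large. So the generating function of these walks is almost a matrix martingale, and we can keep it away from a pole.

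Several tools are borrowed. The generating function is the inverse of a weighted Ihara--Bass matrix; see \cite{Bas92,WF09,BC19}. Using traces of resolvent powers as a potential is a form of the barrier method \cite{BSS12,LS15}; see \cite{WLZ26} for recent related derandomizations. The last few edges are handled by a delocalization argument going back to Kahale \cite{Kah95}, as in \cite{Alo21,Par20}.

\subsection{Fractional regular graphs}

Let $V$ be a set of $n$ vertices, each with $d$ \emph{half-edges}, and let $\Omega$ be the set of all $dn$ half-edges. Let $\partial:\mathbb R^V\to\mathbb R^\Omega$ copy the value at each vertex to its half-edges, and put
\[
C=\partial\partial^\top-I.
\]
Thus $C_{hh'}=1$ if $h,h'$ are distinct half-edges at the same vertex, and $C_{hh'}=0$ otherwise. A $d$-regular graph $G$ is given by a perfect matching of $\Omega$, whose permutation matrix we call $S_G$. Then $A_G=\partial^\top S_G\partial$, and the powers of $S_GC$ count non-backtracking walks.

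\begin{definition}
A \emph{fractional graph} is a symmetric doubly stochastic matrix $S$ indexed by $\Omega$. For real $u$ with $|u|<1$, put
\[
H_u(S)=\partial^\top(I+uS)^{-1}\partial-(d-1)I.
\]
We call $S$ \emph{$u$-positive} if $H_u(S)$ is positive definite on $\one^\perp$.
\end{definition}

For a graph we have $S_G^2=I$, so
\begin{equation}\label{eq:bass}
H_u(S_G)=\frac{(1+(d-1)u^2)I-uA_G}{1-u^2}.
\end{equation}
Hence positivity at both $u$ and $-u$, for $u$ just below $1/\sqrt{d-1}$, says that $G$ is near-Ramanujan.

The matrices $\partial,\partial^\top,C,S$ map constants to constants and $\one^\perp$ to $\one^\perp$. We write $\Pi$ for the orthogonal projection onto $\one^\perp$ in either space. An inverse taken on $\one^\perp$ is always extended by zero on the constants. Matrix norms are operator norms.

\begin{fact}\label{fact:inv}
The matrix $H=H_u(S)$ is invertible on $\one^\perp$ if and only if $I-uCS$ is. If their inverses are $R$ and $Y$, and $D=(I+uS)^{-1}$, then
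\[
Y\partial=D\partial R,\qquad R=\Pi+u\partial^\top SY\partial,\qquad Y=(D+uD\partial R\partial^\top SD)\Pi.
\]
\end{fact}
\begin{proof}
Since $uSD=I-D$, we have $H=I-u\partial^\top SD\partial$. Therefore
\[
(I-uCS)D=I-u\partial\partial^\top SD,\qquad (I-uCS)D\partial=\partial H.
\]
If $H$ is invertible on $\one^\perp$, these identities show that the stated formula for $Y$ is a right inverse of $I-uCS$ there. The converse follows from the second identity, since $D\partial$ is injective. That identity also gives $Y\partial=D\partial R$, and so $u\partial^\top SY\partial=(I-H)R=R-\Pi$.
\end{proof}

We write $R_u(S)$ for $R$ when we need to show its arguments.

\section{Girth preserving degree reduction}\label{sec:thin}

In this section we prove Theorem~\ref{thm:thin}. Implied constants may depend on all fixed parameters, but not on $n$ or on the current fractional graph.

The vertices of $\thin(X)$ are the triples $(x,\mathcal E,i)$, where $x$ is a vertex of $X$, $\mathcal E$ is a set of $d$ edges at $x$, and $i\in[s]$. There are $n=s\binom{q+1}d|X|$ of them. The vertex $(x,\mathcal E,i)$ has one half-edge for each $e\in\mathcal E$. The half-edges with given $x$ and $e$ form the \emph{bundle} $B(x,e)$, which has size $b=s\binom q{d-1}$.

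To \emph{resolve} an edge $e=xy$ of $X$ is to choose a perfect matching between $B(x,e)$ and $B(y,e)$. A partial set of choices defines a fractional graph. Its block between $B(x,e)$ and $B(y,e)$ is the chosen permutation matrix if $e$ is resolved, and has all entries $1/b$ otherwise. Resolving every edge gives a $d$-regular graph. All choices give large girth, and we will find choices that also give small $\lambda$.

\subsection{The girth of $\thin(X)$}

\begin{fact}\label{fact:girth}
However the edges are resolved, the resulting graph has girth at least $\girth(X)$.
\end{fact}
\begin{proof}
The map $(x,\mathcal E,i)\mapsto x$ sends distinct edges at a vertex to distinct edges of $X$. So it sends a cycle to a closed non-backtracking walk of the same length, and such a walk contains a cycle.
\end{proof}

\subsection{A potential that is almost a supermartingale}

We state what we need from a single random decision in a form that also covers Section~\ref{sec:uniform}. Fix $0<\theta\le1/4$ and $r\ge1$, and put $T=\lfloor\theta\log_{d-1}n\rfloor$. The parameter $j$ below will be the number of decisions still to be made.

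\begin{definition}[$j$-step]
Let $S$ be a fractional graph and $S'$ a random fractional graph. We call $S\to S'$ a \emph{$j$-step} if $S'-S=UWU^\top$ for random matrices $U,W$, and the following hold.
\begin{enumerate}
\item[(S1)] Every entry of $(SC)^t$ is at most $2$, for $0\le t\le T$.
\item[(S2)] In every outcome, $U$ has at most $r$ columns and $\|W\|\le r$. Each column is a standard basis vector $e_h$ or has norm at most $n^{-\theta}$. If $e_h$ and $e_{h'}$ are columns, possibly the same one, then $(C(SC)^t)_{h'h}\le n^{-\theta}$ for $0\le t<T$.
\item[(S3)] $\|\E[S'-S]\|\le n^{-\theta}/j$ and $\E[UU^\top]\preceq(r/j)I$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:step}
Fix $u$ with $0<|u|<1/\sqrt{d-1}$. There are positive integers $k,\kappa$, depending only on $d,\theta,r,|u|$, such that the following holds for large $n$. Suppose that $S$ is $u$-positive, that $\tr R_u(S)^k\le n^3$, and that $S\to S'$ is a $j$-step. Then $S'$ is $u$-positive in every outcome, and
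\[
\E\tr R_u(S')^k\le\Bigl(1+\frac\kappa j\Bigr)\tr R_u(S)^k.
\]
\end{lemma}

\begin{proof}
Put $\rho=|u|\sqrt{d-1}<1$. Choose $0<\beta\le\theta/2$ such that $\rho^T=O(n^{-2\beta})$, and let $k=\lceil3/\beta\rceil$. Let $R,Y,D$ be as in Fact~\ref{fact:inv}, and put
\[
Z=S'-S,\qquad F=Y\partial,\qquad Q=YC=CY^\top,\qquad M=U^\top F.
\]
Since $R\succeq0$, we have $\|R\|\le n^{3/k}\le n^\beta$. By Fact~\ref{fact:inv}, the norms of $Y,F,Q$ are $O(n^\beta)$.

\medskip\noindent\emph{Local estimates.} We claim that in every outcome
\begin{equation}\label{eq:local}
\|M\|=O(1),\qquad \|U^\top QU\|=O(n^{-\beta}).
\end{equation}
A column of $U$ of norm at most $n^{-\theta}$ contributes $O(n^{\beta-\theta})=O(n^{-\beta})$ to either quantity, so consider the columns $e_h$. The vector $(SC)^te_h$ is nonnegative and has sum $(d-1)^t$. By (S1), its squared norm is at most $2(d-1)^t$ for $t\le T$. As $Y^\top$ inverts $I-uSC$ on $\one^\perp$,
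\begin{equation}\label{eq:series}
Y^\top e_h=\sum_{t<T}u^t\,\Pi(SC)^te_h+u^TY^\top(SC)^Te_h.
\end{equation}
The sum has norm at most $\sqrt2/(1-\rho)$, and the last term has norm $O(n^\beta\rho^T)=O(n^{-\beta})$. Since $F^\top=\partial^\top Y^\top$, this gives the first bound in \eqref{eq:local}.

For the second bound, multiply \eqref{eq:series} by $e_{h'}^\top C$. For $t<T$, condition (S2) gives
\[
(C\Pi(SC)^t)_{h'h}=(C(SC)^t)_{h'h}-\frac{(d-1)^{t+1}}{dn}=O(n^{-\theta}).
\]
Summing against $u^t$ shows that $Q_{h'h}=O(n^{-\beta})$, as claimed.

\medskip\noindent\emph{Positivity.} For $0\le\xi\le1$, the matrix $S+\xi Z$ is a fractional graph, and on $\one^\perp$
\[
I-uC(S+\xi Z)=(I-uCS)(I-u\xi QZ).
\]
The nonzero eigenvalues of $QZ$ are those of $U^\top QUW$, which are $O(n^{-\beta})$. So the product is invertible. By Fact~\ref{fact:inv}, no eigenvalue of $H_u(S+\xi Z)$ on $\one^\perp$ passes through zero as $\xi$ varies. Hence $S'$ is $u$-positive.

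\medskip\noindent\emph{The change in $R$.} Use primes for the matrices of $S'$. The resolvent identity gives $Y'-Y=uQZY'$. Also $Y^\top=I+uSQ$ on $\one^\perp$, which contains the range of $Z$. Thus
\[
S'Y'-SY=ZY'+S(Y'-Y)=Y^\top ZY'.
\]
By Fact~\ref{fact:inv}, $R'-R=uF^\top ZF'$. From $F'=F+uQZF'$ we get $U^\top F'=(I-uU^\top QUW)^{-1}M$. Therefore
\begin{equation}\label{eq:update}
\Delta:=R'-R=M^\top\widetilde WM,\qquad \widetilde W=uW(I-uU^\top QUW)^{-1},
\end{equation}
and $\|\widetilde W-uW\|=O(n^{-\beta})$ by \eqref{eq:local}.

\medskip\noindent\emph{The change in the trace.} For integers $t\ge0$ put $\mu_t=\tr(MR^tM^\top)$. Since $F=D\partial R$, we have $\tr(FR^tF^\top)=O(\tr R^{t+2})$. So (S3) gives
\begin{equation}\label{eq:mu}
\E\mu_t=\tr\bigl(FR^tF^\top\,\E[UU^\top]\bigr)=O(1/j)\tr R^{t+2}.
\end{equation}
Expand $\tr(R+\Delta)^k$ into $2^k$ terms. By \eqref{eq:update}, each term with exactly one factor $\Delta$ equals
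\[
\tr(R^{k-1}\Delta)=u\tr(FR^{k-1}F^\top Z)+O(n^{-\beta})\mu_{k-1}.
\]
By (S3) and \eqref{eq:mu}, its expectation is $O(n^{-\beta}/j)\tr R^{k+1}$. This is $O(1/j)\tr R^k$, because $\|R\|\le n^\beta$.

A term with $i\ge2$ factors $\Delta$ has absolute value $O(\mu_{t_1}\cdots\mu_{t_i})$, where $t_1+\dots+t_i=k-i$. Since $M\one=0$, the numbers $\mu_t$ are the moments of a positive measure on the eigenvalues of $R$ on $\one^\perp$. Its mass is $\mu_0=O(1)$ by \eqref{eq:local}. These eigenvalues are at least $1/\|H_u(S)\|$, which is bounded below by a positive constant. H\"older's inequality now gives
\[
\mu_{t_1}\cdots\mu_{t_i}\le\mu_0^{\,i-1}\mu_{k-i}=O(\mu_{k-2}).
\]
By \eqref{eq:mu}, the expectation of this term is also $O(1/j)\tr R^k$. Adding up the terms proves the lemma.
\end{proof}

The product of the factors $1+\kappa/j$ over all $j$ is too large, so we stop early. Given $0<u<1/\sqrt{d-1}$, call $S$ \emph{good} if it is both $u$-positive and $(-u)$-positive. Put
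\[
\eta=\min\{\theta,1/(2\kappa)\},\qquad j_*=\lceil n^{1-\eta}\rceil.
\]
For good $S$ and $j_*\le j\le dn$, define
\[
\Psi_j(S)=n^{-3}\bigl(\tr R_u(S)^k+\tr R_{-u}(S)^k\bigr)\prod_{j_*<i\le j}\Bigl(1+\frac\kappa i\Bigr).
\]

\begin{corollary}\label{cor:psi}
Let $S$ be good.
\begin{enumerate}
\item[(a)] If $\|R_{\pm u}(S)\|=O(1)$, then $\Psi_j(S)=O(n^{-3/2})$.
\item[(b)] If $j>j_*$, $\Psi_j(S)<1$ and $S\to S'$ is a $j$-step, then $S'$ is good in every outcome and $\E\Psi_{j-1}(S')\le\Psi_j(S)$.
\end{enumerate}
\end{corollary}
\begin{proof}
The product lies between $1$ and $(j/j_*)^\kappa=O(n^{1/2})$. The upper bound gives (a). The lower bound lets us apply Lemma~\ref{lem:step} to $u$ and $-u$, which gives (b).
\end{proof}

\subsection{The last edges}

The remaining $j_*$ decisions can be made arbitrarily, provided they are spread out.

\begin{lemma}\label{lem:finish}
Let $G$ be a $d$-regular graph of girth greater than $2L$, and let $\mathcal U\subseteq\Omega$ be a union of edges of $G$. Suppose that a good fractional graph $S$ agrees with $S_G$ in all rows outside $\mathcal U$. Suppose also that each ball of radius $L$ in $G$ contains at most $2J$ vertices with a half-edge in $\mathcal U$. Then
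\[
\lambda(G)\le\frac1u+(d-1)u+\frac{8dJ}{uL}.
\]
\end{lemma}
\begin{proof}
Let $f\perp\one$ be a unit eigenvector with eigenvalue $\lambda$. We may assume that $|\lambda|\ge2\sqrt{d-1}$. For $1\le t\le L$, the sum of $f$ over the sphere of radius $t$ around $v$ is $p_t(\lambda)f(v)$, where
\[
p_1=\lambda,\qquad p_2=\lambda^2-d,\qquad p_{t+1}=\lambda p_t-(d-1)p_{t-1}\quad(t\ge2).
\]
Put $a_t=p_t(|\lambda|)/(d-1)^{t/2}$. Then $a_1\ge2$, $a_2=a_1^2-d/(d-1)\ge a_1$, and $a_{t+1}=a_1a_t-a_{t-1}$. By induction the sequence is nondecreasing, so $p_t(\lambda)^2\ge4(d-1)^t$.

The sphere has $d(d-1)^{t-1}$ vertices. By Cauchy--Schwarz, the sum of $f^2$ over it is at least $f(v)^2$. Let $V_{\mathcal U}$ be the set of vertices with a half-edge in $\mathcal U$. Summing over $t$ and over $v\in V_{\mathcal U}$ gives
\[
\sum_{v\in V_{\mathcal U}}f(v)^2\le2J/L.
\]

Choose $w\in\{u,-u\}$ with $w\lambda>0$. Both $S$ and $S_G$ are block diagonal with respect to $\mathcal U$ and its complement. So $(I+wS)^{-1}-(I+wS_G)^{-1}$ is supported on $\mathcal U\times\mathcal U$, and its norm is at most $2/(1-u)$. By \eqref{eq:bass},
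\[
0<f^\top H_w(S)f\le\frac{1+(d-1)u^2-u|\lambda|}{1-u^2}+\frac{2d}{1-u}\cdot\frac{2J}L.
\]
Rearranging proves the lemma.
\end{proof}

\paragraph{Choice of constants.} Given $d,\epsilon,\theta,r$, first choose a rational $0<u<1/\sqrt{d-1}$ with
\[
1/u+(d-1)u\le2\sqrt{d-1}+\epsilon/2.
\]
This determines $k,\kappa,\eta$. Then set $J=\lceil2/\eta\rceil$ and $L=\lceil16dJ/(u\epsilon)\rceil$. With these constants, Lemma~\ref{lem:finish} concludes that $\lambda(G)\le2\sqrt{d-1}+\epsilon$.

\subsection{Bounding $\lambda(\thin(X))$}

We return to the bundles. Take $r=2b$, and take $\theta$ small enough that $\girth(X)>2T+2$ for all large $X$. Write $S_X,C_X$ for the half-edge matrices of $X$. Their rows and columns are indexed by the pairs $(x,e)$, and hence by the bundles.

\begin{lemma}\label{lem:start}
The fractional graph $S$ with no edge resolved is good, and $\|R_{\pm u}(S)\|=O(1)$.
\end{lemma}
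\begin{proof}
Let $P$ be the orthogonal projection onto the functions that are constant on each bundle. The matrix $S$ vanishes on $\ker P$ and acts on the range of $P$ as $S_X$. Let $e\ne e'$ be edges at $x$. Among the $d$-sets of edges at $x$ that contain $e$, a fraction $(d-1)/q$ contain $e'$. So $PCP$ acts on the range of $P$ as $\frac{d-1}qC_X$.

It follows that for $|w|\le u$, the matrix $I-wCS$ is block triangular, with diagonal blocks
\[
I-vC_XS_X\quad\text{and}\quad I,\qquad\text{where }v=w(d-1)/q.
\]
By the hypothesis on $\lambda(X)$,
\[
1+qv^2-|v|\lambda(X)\ge\Bigl(1-\frac{|v|q}{\sqrt{d-1}}\Bigr)\bigl(1-|v|\sqrt{d-1}\bigr)\ge\bigl(1-u\sqrt{d-1}\bigr)^2.
\]
Apply \eqref{eq:bass} and Fact~\ref{fact:inv} to $X$, with degree $q+1$. They show that $I-vC_XS_X$ has an inverse of norm $O(1)$ on $\one^\perp$. The same then holds for $I-wCS$ and, by Fact~\ref{fact:inv}, for $H_w(S)$. Since $H_0(S)=I$, continuity in $w$ gives positivity at $w=\pm u$.
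\end{proof}

\begin{lemma}\label{lem:isstep}
Suppose that $j$ edges of $X$ are unresolved. Choosing one of them uniformly and resolving it by a uniform matching is a $j$-step.
\end{lemma}
\begin{proof}
Let the columns of $U$ be the $2b$ basis vectors of the two bundles of the chosen edge, and let $W$ be the change in that block. Then $\|W\|\le2$, $\E[S'-S]=0$ and $\E[UU^\top]\preceq I/j$. This gives (S3).

Each block of $S$ or $C$ between two bundles is nonnegative with row sums at most $1$. It vanishes unless the corresponding entry of $S_X$ or $C_X$ is $1$. So every entry of $(SC)^t$ or $C(SC)^t$ is at most the corresponding entry of $(S_XC_X)^t$ or $C_X(S_XC_X)^t$. For $t\le T$, the girth bound shows that the entries of $(S_XC_X)^t$ are at most $1$. It also shows that $C_X(S_XC_X)^t$ vanishes on the $2\times2$ block of each edge of $X$, because a nonzero entry there would yield a cycle of length at most $t+1$. This gives (S1) and (S2).
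\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:thin}]
When $j\ge j_*$ edges are unresolved, let $c_x$ be the number of them with an endpoint within distance $L$ of $x\in V(X)$. Put
\[
\Xi_j=\frac{\binom{j_*}J}{\binom jJ}\sum_{x\in V(X)}\binom{c_x}J.
\]
A given set of $J$ unresolved edges survives the step of Lemma~\ref{lem:isstep} with probability $1-J/j$. Hence $\E\,\Xi_{j-1}=\Xi_j$. At the start, $j=|E(X)|=\Theta(n)$ and $c_x=O(1)$, so $\Xi_j=O(n^{1-\eta J})=O(1/n)$. Together with Lemma~\ref{lem:start} and Corollary~\ref{cor:psi}(a), this shows that initially $\Psi_j+\Xi_j<1$.

While $j>j_*$, the algorithm tries all $j\cdot b!$ ways to resolve one edge, and keeps one that minimizes $\Psi_{j-1}+\Xi_{j-1}$. By Corollary~\ref{cor:psi}(b), the fractional graph stays good and this sum stays below $1$. When $j=j_*$, the algorithm resolves the other edges arbitrarily and outputs the resulting graph $\thin(X)$.

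Let $S$ be the fractional graph at time $j_*$, and let $\mathcal U$ be the union of the bundles unresolved at that time. Since $\Xi_{j_*}<1$, we have $c_x<J$ for all $x$. The projection to $X$ is injective on balls of radius $L$, because $\girth(X)>2L$. So each such ball contains at most $2J$ vertices with a half-edge in $\mathcal U$. Fact~\ref{fact:girth} and Lemma~\ref{lem:finish} give the girth and eigenvalue bounds.

The algorithm evaluates $O(n^2)$ potentials. Each evaluation needs a constant number of inversions and products of rational matrices of order $O(n)$, which can be done exactly in polynomial time.
\end{proof}

\begin{remark}\label{rem:bip}
Theorem~\ref{thm:thin} also holds for bipartite $X$, if the least eigenvalue is disregarded in both the hypothesis and the conclusion. The $\pm1$ vector of the bipartition is an eigenvector of $C$, and it has eigenvalue $-1$ for every $S$ that occurs. One lets $\Pi$ project away from this vector as well. In the proof of \eqref{eq:local}, the term $(d-1)^{t+1}/(dn)$ at most doubles, and nothing else changes.
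\end{remark}

\section{Almost all graphs of girth $c\log_{d-1}n$ are near-Ramanujan}\label{sec:uniform}

We now prove Theorem~\ref{thm:uniform}. Put $g=\lceil c\log_{d-1}n\rceil$. Choose a uniform perfect matching $\sigma$ of $\Omega$ among those whose graph has girth at least $g$. Such matchings exist by \cite{ES63}. Every simple graph arises from $(d!)^n$ matchings, so the graph $G$ of $\sigma$ has the required distribution.

Reveal the edges of $\sigma$ in a uniformly random order. When $j$ edges are hidden, let $\mathcal U$ be the set of their $m=2j$ half-edges. Let $S_j$ agree with $S_G$ outside $\mathcal U\times\mathcal U$ and have all entries $1/m$ on $\mathcal U\times\mathcal U$. Given the past, $\sigma$ is uniform among the completions of girth at least $g$. For $x,y\in\mathcal U$, let $P_{xy}$ be the conditional probability that $\sigma(x)=y$. A switching argument, in the style of \cite{MWW04}, shows that $P$ is nearly uniform.

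\begin{lemma}\label{lem:switch}
$\|P-\one_{\mathcal U}\one_{\mathcal U}^\top/m\|=O(n^c/m)$.
\end{lemma}
\begin{proof}
Fix $x\in\mathcal U$. For a completion $\sigma$ and $z\in\mathcal U$, call $(\sigma,z)$ \emph{far} if the edges $\{x,\sigma(x)\}$ and $\{z,\sigma(z)\}$ are at distance at least $g$. For each $\sigma$, only $O(n^c)$ choices of $z$ are not far.

For a far pair, replace these two edges by $\{x,z\}$ and $\{\sigma(x),\sigma(z)\}$, and call the result $\sigma'$. A cycle through a new edge contains a path of unchanged edges that joins either the two removed edges or the two ends of one removed edge. That path has length at least $g-1$, so $\sigma'$ has girth at least $g$.

For fixed $z$, we can recover $\sigma$ from $\sigma'$ and $\sigma(x)$. So the map $\sigma\mapsto\sigma'$ is at most $m$-to-one, and
\[
P_{xz}\ge\frac1m\Pr[(\sigma,z)\text{ is far}].
\]
Hence $\sum_z\max\{1/m-P_{xz},0\}=O(n^c/m)$. Since $\sum_zP_{xz}=1$, also $\sum_z|P_{xz}-1/m|=O(n^c/m)$. The norm of a symmetric matrix is at most its largest absolute row sum.
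\end{proof}

\begin{lemma}\label{lem:unifstep}
Let $\theta=\min\{c,1-c\}/3$ and $r=10$. For large $n$ and $j\ge n^{1-\theta}$, conditionally on the past, $S_j\to S_{j-1}$ is a $j$-step.
\end{lemma}
\begin{proof}
Write $S=S_j$. The next edge is $\{x,y\}$, where $x$ is uniform in $\mathcal U$ and $y=\sigma(x)$. With $z=e_x+e_y$ and $w=\one_{\mathcal U}/m$, we have
\[
S_{j-1}-S=e_xe_y^\top+e_ye_x^\top+\frac{2m\,ww^\top-m(wz^\top+zw^\top)+zz^\top}{m-2}.
\]
This has the form $UWU^\top$ with $U=(e_x,e_y,w)$ and $\|W\|\le10$. Also $\|w\|=m^{-1/2}\le n^{-\theta}$ and $\E[UU^\top]\preceq(3/m)I$. Using $\E z=2w$ and $\E[e_xe_y^\top]=P/m$, we get
\[
\|\E[S_{j-1}-S]\|\le\frac2m\bigl\|P-\one_{\mathcal U}\one_{\mathcal U}^\top/m\bigr\|+O(m^{-2})=\frac{O(n^{c+\theta-1})}j\le\frac{n^{-\theta}}j.
\]
This gives (S3).

Let $S^\circ=S-\one_{\mathcal U}\one_{\mathcal U}^\top/m$ be the matrix of the revealed edges. We have $g>2T+2$, and $\{x,y\}$ is an edge of $G$. So for $t\le T$, the entries of $(S^\circ C)^t$ are at most $1$, and $C(S^\circ C)^t$ vanishes on $\{x,y\}\times\{x,y\}$. Moreover,
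\[
(SC)^t-(S^\circ C)^t=\sum_{i<t}(S^\circ C)^i\,\frac{\one_{\mathcal U}\one_{\mathcal U}^\top}m\,C(SC)^{t-1-i}.
\]
The entries of this difference are at most $t(d-1)^t/m\le Tn^{2\theta-1}=o(n^{-\theta})$. Multiplying by $C$ increases this bound by a factor $d-1$. Thus (S1) and (S2) hold.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
Choose the constants as after Lemma~\ref{lem:finish}. At the start, $j=dn/2$ and $S_j$ vanishes on $\one^\perp$, so $R_{\pm u}(S_j)=\Pi$. Follow $\Psi_j(S_j)$ as $j$ decreases, stopping when it is at least $1$ or when $j=j_*$. By Lemma~\ref{lem:unifstep} and Corollary~\ref{cor:psi}, this is a nonnegative supermartingale with initial value $O(n^{-3/2})$. Hence $S_{j_*}$ is good with probability $1-O(n^{-3/2})$.

Given $G$, the last $j_*$ edges form a uniform subset of its edges. The probability that $J$ of them meet some ball of radius $L$ is $O(n\cdot n^{-\eta J})=O(1/n)$. Outside these two exceptional events, Lemma~\ref{lem:finish} applies.
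\end{proof}

\section{Explicit near-Ramanujan graphs of girth $(\frac43-\epsilon)\log_qN$}\label{sec:explicit}

It remains to supply the input to $\thin$. The graphs are standard arithmetic quotients of a tree, as in \cite{LPS88,Mar88,Liv01}. What we add is the bound on their odd cycles.

\subsection{Review of Ramanujan graphs from quaternions}

Write $q=p^f$ with $p$ prime. Let $\KK$ be a totally real number field of degree $f$ in which $\fp=(p)$ is prime. To obtain one, take a monic $\phi\in\ZZ[x]$ of degree $f$ that is irreducible modulo $p$. For a large integer $t$, the polynomial $\prod_{i=1}^f(x-itp)+\phi(x)-x^f$ has only real roots and is congruent to $\phi$, so we may adjoin one of its roots to $\mathbb Q$.

Let $\mathbb B$ be the quaternion algebra over $\KK$ with
\[
\mathbf i^2=-p,\qquad \mathbf j^2=1-8p,\qquad \mathbf{ij}=-\mathbf{ji}.
\]
It is definite at every real place, so it is a division algebra. It splits at $\fp$, because $1-8p$ is a square in $\mathbb Q_p$. Thus $\mathbb B^\times$ acts on the Bruhat--Tits tree $\TT$ of $\mathrm{PGL}_2(\KK_\fp)$, which is $(q+1)$-regular. An element exchanges the two color classes of $\TT$ exactly when its reduced norm has odd valuation at $\fp$.

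Let $\mathcal O$ be the span of $1,\mathbf i,\mathbf j,\mathbf{ij}$ over $\mathcal O_\KK[1/p]$. Let $\Lambda$ be the group of elements of $\mathcal O$ with reduced norm in $p^\ZZ$, and let $\Lambda^1$ be its subgroup of norm $1$. The quotient $\Lambda^1\backslash\TT$ is finite.

Choose a prime $\ell\nmid2p(8p-1)$ that splits completely in $\KK(\sqrt p)$, and a prime $\fl$ of $\KK$ above it. Then $\KK_\fl=\mathbb Q_\ell$, $\sqrt p\in\ZZ_\ell^\times$, and the completion of $\mathcal O$ at $\fl$ is $M_2(\ZZ_\ell)$. By strong approximation \cite[Chapter~28]{Voi21}, $\Lambda^1$ is dense in $\mathrm{SL}_2(\ZZ_\ell)$.

We use two deep theorems. The first combines the Jacquet--Langlands correspondence with the Ramanujan bound for Hilbert modular forms of parallel weight two.

\begin{theorem}[\cite{Liv01,Bla06}; see \cite{Lub94} for $\KK=\mathbb Q$]\label{thm:ram}
Let $\Gamma$ be a congruence subgroup of $\Lambda^1$. Every eigenvalue of the adjacency operator of $\TT$ on $\Gamma$-invariant functions is $\pm(q+1)$ or has absolute value at most $2\sqrt q$.
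\end{theorem}

The second is Roth's theorem in the form due to Ridout and Lang. We use it with target $\alpha$ at $\fl$ and target $\infty$ at $\fp$. Normalize absolute values in the standard way, so that $|p|_\fp=1/q$ and $|\ell|_\fl=1/\ell$, and put $\mathrm{Ht}(\tau)=\prod_v\max\{1,|\tau|_v\}$.

\begin{theorem}[{\cite{Rid58}, \cite[Section~6.2]{BG06}}]\label{thm:roth}
Let $\alpha\in\KK_\fl$ be algebraic over $\KK$, and let $\delta>0$. There is $c_0>0$ such that every $\tau\in\KK$ with $\tau\ne\alpha$ satisfies
\[
\frac{\min\{1,|\tau-\alpha|_\fl\}}{\max\{1,|\tau|_\fp\}}\ge c_0\,\mathrm{Ht}(\tau)^{-2-\delta}.
\]
\end{theorem}

\subsection{Excluding short odd cycles}

For $i\ge1$, let $\Lambda_i$ be the kernel of $\Lambda\to\mathrm{PGL}_2(\ZZ/\ell^i\ZZ)$, and let $X_i=\Lambda_i\backslash\TT$.

\begin{lemma}\label{lem:disp}
Fix $\delta>0$. If a non-scalar $\gamma\in\Lambda_i$ moves some vertex of $\TT$ a distance $t$, then
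\[
t\ge\frac{4i\log_q\ell}{1+\delta}-O(1).
\]
\end{lemma}
\begin{proof}
After multiplying by a power of $p$, we may assume that $\gamma$ has reduced norm $\nu\in\{1,p\}$. Let $\tau\in\mathcal O_\KK[1/p]$ be its reduced trace, and put $h=\max\{1,|\tau|_\fp\}$.

Write $\gamma$ in a basis of a lattice representing the given vertex. The absolute values of its two elementary divisors have ratio $q^t$ and product $|\nu|_\fp\le1$. So all its entries have absolute value at most $q^{t/2}$, and $h\le q^{t/2}$. At every real place, definiteness gives $|\tau|\le2\sqrt p$. Hence $\mathrm{Ht}(\tau)=O(h)$.

We have $\tau^2-4\nu=(2\gamma-\tau)^2$. This is nonzero because $\mathbb B$ is a division algebra. It is divisible by $\ell^{2i}$ in $\ZZ_\ell$ because $\gamma$ is scalar modulo $\ell^i$. Its two factors $\tau\pm2\sqrt\nu$ differ by a unit. Therefore
\[
0<|\tau-\alpha|_\fl\le\ell^{-2i}\qquad\text{for some }\alpha\in\{\pm2,\pm2\sqrt p\}.
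\]
Theorem~\ref{thm:roth}, applied to these four values, gives $h^{-2-\delta}=O(\ell^{-2i}/h)$. So $\ell^{2i}=O(h^{1+\delta})=O(q^{t(1+\delta)/2})$, and we take logarithms.
\end{proof}

Even distances correspond to $\nu=1$. There $\alpha$ is rational and the product formula suffices, which is the argument of \cite{LPS88}. Roth's theorem is needed only for odd distances.

\begin{proof}[Proof of Theorem~\ref{thm:base}]
By Lemma~\ref{lem:disp}, there is an $i_0$ such that for $i\ge i_0$, every non-scalar element of $\Lambda_i$ moves every vertex a distance at least $3$. For such $i$, the graph $X_i$ is finite, simple, connected and $(q+1)$-regular. Its girth is the least of these distances.

The kernel of $\mathrm{PGL}_2(\ZZ/\ell^{i+1}\ZZ)\to\mathrm{PGL}_2(\ZZ/\ell^i\ZZ)$ has order $\ell^3$. Since $\ell$ is odd, it lies in the image of $\mathrm{SL}_2(\ZZ_\ell)$, and hence in the image of $\Lambda^1$. So $|X_{i+1}|=\ell^3|X_i|$. Lemma~\ref{lem:disp}, with $\delta$ arbitrarily small, now gives $\girth(X_i)\ge(\frac43-o(1))\log_q|X_i|$.

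The quaternion $\mathbf i$ has norm $p$, so $\mathbf i/\sqrt p\in\mathrm{SL}_2(\ZZ_\ell)$. Choose $\gamma\in\Lambda^1$ congruent to it modulo $\ell^i$. Then $\mathbf i\gamma^{-1}$ lies in $\Lambda_i$ and exchanges the color classes of $\TT$. Thus $X_i$ is not bipartite. As $\Lambda_i$ contains a congruence subgroup of $\Lambda^1$, Theorem~\ref{thm:ram} gives $\lambda(X_i)\le2\sqrt q$.

Finally, the fundamental group of $X_{i_0}$ is $\Lambda_{i_0}$ modulo scalars. Fix a spanning tree of $X_{i_0}$, label its edges by $1$, and label the other edges by the corresponding generators. This is a finite amount of data depending only on $q$. Reduce the labels modulo $\ell^i$ by Hensel lifting, and form the lift of $X_{i_0}$ with fiber $\mathrm{PGL}_2(\ZZ/\ell^i\ZZ)$. Then $X_i$ is a connected component of this lift, so it can be built in time $\mathrm{poly}(\ell^i)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
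Take the largest $i$ for which $n_0=\binom{q+1}d|X_i|$ is at most $\epsilon n$, and put $s=\lceil n/n_0\rceil$. Since $n_0>\epsilon n/\ell^3$, the integer $s$ takes only finitely many values for fixed $d$ and $\epsilon$. Apply Theorem~\ref{thm:thin} to $X_i$ with this $s$. The output has $N=sn_0\in[n,(1+\epsilon)n]$ vertices and is $\epsilon$-near-Ramanujan. Since $N=O(|X_i|)$, its girth is at least $(\frac43-o(1))\log_qN$.
\end{proof}

\section{Open problems}

\begin{itemize}
\item Can the $\epsilon$ in the eigenvalue bound of Theorem~\ref{thm:main} be removed when $d-1$ is not a prime power? Our proof does not do this, because the local estimates \eqref{eq:local} need $|u|$ strictly below $1/\sqrt{d-1}$.

\item How large can the girth of a near-Ramanujan graph be? By Theorem~\ref{thm:thin} and Remark~\ref{rem:bip}, any improvement for Ramanujan graphs of one degree, bipartite or not, carries over to all smaller degrees.

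\item Roth's theorem is ineffective, so we have no bound on how large $n$ must be for the girth guarantee in Theorem~\ref{thm:main}. Is there an effective proof? In the bipartite setting the issue does not arise, since Remark~\ref{rem:bip} applies to the graphs of \cite{LPS88}.
\end{itemize}

\end{document}
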